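\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbf{A}_\Q}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\CBT}{C_{\mathrm{BT}}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\an}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}

\newtheorem{lemma}{Lemma}[section]
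\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\title{\sffamily\bfseries On the leading constant in Manin's conjecture\\ for Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a terminal Gorenstein Fano threefold with more rational points of bounded height than Batyrev and Tschinkel predict, for every anticanonical height and outside every thin set. It follows that their conjecture fails in every dimension at least three. The surplus is caused by transcendental Brauer classes on the smooth locus, and these cannot occur in lower dimension.
\end{abstract}

\section{Introduction}
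Peyre \cite{Peyre} proposed a value for the leading constant in Manin's conjecture \cite{FMT}, and Batyrev--Tschinkel \cite{BT} extended the proposal to singular Fano varieties. Chan, Koymans, Rome and Santens \cite[Conjecture 1.1]{CKRS} put the extended prediction in the following form.

\begin{conjecture}\label{conj}
Let $V$ be a terminal Fano variety over $\Q$ with smooth locus $U$, and let $\rho$ be the rank of $\Pic U$. Suppose that $U_{\overline\Q}$ is simply connected and that $V(\Q)$ is not thin. Then each anticanonical height $H$ admits a thin set $\Omega\subset V(\Q)$ for which
\[
\#\{P\in V(\Q)\setminus\Omega: H(P)\le B\}\sim \CBT B(\log B)^{\rho-1},
\]
where
\[
\CBT=\frac{\alpha(U)}{(\rho-1)!}\,\#\mathrm H^1(\Q,\Pic U_{\overline\Q})\,\tau(\overline{U(\Q)}).
\]
Here $\alpha(U)$ is the integral of $e^{-\langle -K_V,\cdot\rangle}$ over the dual of the effective cone, $\tau$ is the Tamagawa measure, and the closure is taken in $U(\A)$.
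\end{conjecture}

The same authors disproved this conjecture \cite[Theorem 1.3 and Corollary 1.4]{CKRS}. Their counterexamples have dimension $5k-1$, where $k$ exceeds an unspecified constant. They are obtained as anticanonical models of fibre products of $k$ conic bundles. The large dimension is essential to their proof, which sets a gain of about $2^{k^2/2}$ from the Brauer group against losses of size $k^{O(k)}$.

In this paper we give a counterexample of dimension three. Let $V$ be the double cover of $\PP^1\times\PP^1\times\PP^1$, branched along a surface of degree $(2,2,2)$, with affine equation
\begin{equation}\label{eq:V}
x^2=f(y,z,w):=153(y^2w+z^2y+w^2z)-360(y^2z+z^2w+w^2y)+721\,yzw.
\end{equation}

\begin{theorem}\label{thm:main}
The variety $V$ is a rational, factorial, terminal Gorenstein Fano threefold with $\rho=3$. It has two singular points, and its smooth locus is geometrically simply connected. For every anticanonical height $H$ and every thin set $\Omega\subset V(\Q)$ we have
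\[
\liminf_{B\to\infty}\frac{\#\{P\in V(\Q)\setminus\Omega: H(P)\le B\}}{B(\log B)^2}\ge\frac43\,\CBT,
\]
and the left-hand side is positive.
\end{theorem}

Taking products gives every higher dimension, with a discrepancy that grows exponentially.

\begin{corollary}\label{cor:main}
Conjecture \ref{conj} is false in every dimension $d\ge3$. More precisely, let $k\ge1$ and $j\ge0$. Then $V'=V^k\times(\PP^1)^j$ is a Gorenstein variety satisfying the hypotheses of the conjecture. For every anticanonical height $H$ and every thin set $\Omega\subset V'(\Q)$ we have
\[
\liminf_{B\to\infty}\frac{\#\{P\in V'(\Q)\setminus\Omega: H(P)\le B\}}{B(\log B)^{3k+j-1}}\ge\Big(\frac43\Big)^{k}\CBT,
\]
and the left-hand side is positive.
\end{corollary}

In particular, the factor $2$ of \cite[Corollary 1.4]{CKRS} is exceeded in every dimension $d\ge9$. The larger Tamagawa number originally used in \cite{BT} does not rescue the conjecture for $V$; see Remark \ref{rem:original}.

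\begin{remark}
Three is the least dimension in which a counterexample of this kind can exist. A terminal Fano variety of dimension one or two is a smooth conic or a smooth del Pezzo surface. Its geometric Brauer group is trivial, so Conjecture \ref{conj} coincides with the corrected prediction of \cite[Question 1.6]{CKRS}, in which $\#\mathrm H^1(\Q,\Pic U_{\overline\Q})$ is replaced by $\#(\Br U/\Br\Q)$.
\end{remark}

The full Brauer group also appears in the constant described by Loughran--Santens \cite{LS}. Lehmann--Tanimoto \cite{LT} have found a threefold on which the growth rate itself is wrong, but its anticanonical class is only big.

\subsection{Counting points in dimension three}
The smooth locus of $V$ carries a group of transcendental Brauer classes of order $4$. To contradict the conjecture we must find more than a quarter of the points that this group leads one to expect, so unspecified constants cannot be tolerated.

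We count along the fibres of the three conic bundle structures on $V$, as Frei--Loughran--Sofos \cite{FLS} did for surfaces. Suppose that $y$ and $z$ have heights $Y$ and $Z$. The average of the Peyre constants of the fibres is a correlation of $1*\chi$ along four binary linear forms. Both the conductor of the character $\chi$ and the resultants of the forms have size about $Z^2$. For fixed characters and forms, correlations of this kind were evaluated by Matthiesen \cite{Matthiesen}. We treat the range $Z<Y^{1/3}$ by proving that $1*\chi$ is Gowers uniform in progressions of large modulus. This rests on theorems of Leng--Sah--Sawhney \cite{LSS} and Leng \cite{Leng}.

On the fibres we use an observation of Heath-Brown \cite{HB}: the larger the smallest point of a conic is, the sooner the asymptotic formula for that conic sets in. A second conic bundle structure shows that the smallest point is usually large. Altogether we reach one third of the simplex of possible logarithmic heights of $(y,z,w)$, and there we find four times the predicted number of points.

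We do not obtain an asymptotic formula, and our examples are singular. The following therefore remain open here.

\begin{question}
Does the prediction of \cite[Question 1.6]{CKRS} hold for $V$? Does Conjecture \ref{conj} fail for some smooth Fano variety?
\end{question}

\subsection*{Layout of the paper}
Section \ref{s:geom} describes the geometry of $V$, and Section \ref{s:tam} fixes measures and local conditions. Section \ref{s:conics} counts points on individual fibres. Sections \ref{s:gowers} and \ref{s:char} average the resulting constants and contain most of the work. Section \ref{s:end} assembles the lower bound and deals with thin sets, general heights and products.

\section{Construction of a threefold}\label{s:geom}
\subsection{The equation}
Put $l(m,n)=153n-360m$ and $h(m,n)=153m^2+721mn-360n^2$, so that
\[
f(y,z,w)=l(y,z)w^2+h(y,z)w+yz\,l(y,z).
\]
Write $y=y_0/y_1$, $z=z_0/z_1$, $w=w_0/w_1$ and $x=X/(y_1z_1w_1)$. With $(m,n)=(y_0z_1,y_1z_0)$, the equation of $V$ becomes
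\begin{equation}\label{eq:conic}
X^2=y_1z_1\,l(m,n)\,w_0^2+h(m,n)\,w_0w_1+y_0z_0\,l(m,n)\,w_1^2.
\end{equation}
Thus $(y,z)\colon V\to\PP^1\times\PP^1$ is a conic bundle. The coefficients of $f$ were chosen so that its discriminant splits:
\begin{equation}\label{eq:disc}
\Delta(m,n):=h^2-4mn\,l^2=(m-9n)(9m-25n)(9m-4n)(289m-144n).
\end{equation}
Call the four factors $L_1,\dots,L_4$. Each has the shape $a^2m-b^2n$. Their roots $m/n=e_i$ are $9,\frac{25}9,\frac49,\frac{144}{289}$, and
\begin{equation}\label{eq:seven}
l(e_i,1)=-7k_i^2,\qquad (k_1,k_2,k_3,k_4)=(21,11,1,\tfrac{33}{17}).
\end{equation}
The numbers $e_i$ and $k_i$, the coefficients of the $L_i$ and their pairwise resultants are units at every prime $p>17$.

The automorphisms
\[
(y,z,w,x)\mapsto(z,w,y,x),\qquad (y,z,w,x)\mapsto\Big(\frac1z,\frac1y,\frac1w,\frac x{yzw}\Big)
\]
of $V$ generate a finite group $\Sigma$. It induces all six permutations of the three factors $\PP^1$.

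\subsection{Singularities and Picard group}
Let $U$ be the smooth locus of $V$, and let $D_y,D_z,D_w$ be the polar divisors of $y,z,w$.

\begin{lemma}\label{lem:geom}
The variety $V$ is a rational, factorial, terminal Gorenstein Fano threefold with two singular points, and $U_{\overline\Q}$ is simply connected. The classes $D_y,D_z,D_w$ form a basis of $\Pic U=\Pic U_{\overline\Q}$, they generate the effective cone, and their sum is $-K_V$. In particular,
\[
\CBT=\tfrac12\,\tau(\overline{U(\Q)}).
\]
\end{lemma}

\begin{proof}
The plane cubic $f=0$ is smooth, because it is smooth at $(0:0:1)$ and $\Delta$ is squarefree. So the only singular point of the branch surface with finite coordinates is $(0,0,0)$. By the action of $\Sigma$, the only one with non-zero coordinates is $(\infty,\infty,\infty)$. The singular locus is closed and stable under scaling $(y,z,w)$. Any further singular point would therefore specialise to one of the six other points of $\{0,\infty\}^3$. These form one $\Sigma$-orbit, and at $(0,0,\infty)$ the equation has the non-zero linear part $l(y,z)$.

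Hence $V$ has two singular points, both of the form $x^2=f(y,z,w)$. They are isolated $cD_4$ points, and so are terminal \cite[Theorem 1.1]{Reid}. The Hurwitz formula gives $-K_V=D_y+D_z+D_w$, which is ample. The space $V(\mathbb C)$ is simply connected \cite{Takayama}, as are the links of its singular points \cite[Theorem 5.2]{Milnor}. By van Kampen's theorem, so is $U(\mathbb C)$.

For the class group we use an argument of Samuel, over $F=\Q$ or $\overline\Q$. The element $x$ of the graded domain $A=F[x,y,z,w]/(x^2-f)$ is prime. Substituting $(y,z,w)=x(y',z',w')$ gives $x=1/f(y',z',w')$, so $A[1/x]$ is a localisation of $F[y',z',w']$. Thus $V$ is rational, and $A$ is factorial by Nagata's criterion. Moreover $A^\times=F^\times$. The complement of $\operatorname{Spec}A$ in $V$ is the union of $D_y,D_z,D_w$, which are geometrically integral by \eqref{eq:conic}. So these Cartier divisors form a basis of the class group.

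Finally, the fibres of the three conic bundles are nef, and their classes are twice the dual basis. This determines the effective cone. It follows that $\alpha(U)=1$ and $\mathrm H^1(\Q,\Pic U_{\overline\Q})=0$.
\end{proof}

\subsection{Brauer group}
\begin{lemma}\label{lem:brauer}
The quaternion classes $\mathcal A_i=(-7z,\,L_i(y,z)/L_1(y,z))$, for $i=2,3,4$, lie in $\Br U$. The images of $\mathcal A_2$ and $\mathcal A_3$ generate a subgroup of order $4$ in $\Br U_{\overline\Q}$.
\end{lemma}

\begin{proof}
On $\PP^1\times\PP^1$, the function $L_i/L_1$ restricts to a square on $z=0$ and on $z=\infty$. So $\mathcal A_i$ ramifies only along $L_1=0$ and $L_i=0$, with residue $-7z$. By \eqref{eq:seven}, the fibre over the generic point of $L_j=0$ is $x^2=-7zk_j^2(w+h/2l)^2$, and $-7z$ is a square in its function field. No divisor of $U$ maps to a point of $\PP^1\times\PP^1$. Hence $\mathcal A_i\in\Br U$ by purity.

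By Witt's theorem, the kernel of $\Br\overline\Q(y,z)\to\Br\overline\Q(V)$ is generated by the class of the generic fibre, which ramifies along all four curves $L_j=0$. Each of $\mathcal A_2$, $\mathcal A_3$ and $\mathcal A_2+\mathcal A_3$ ramifies along exactly two of them, so none lies in the kernel.
\end{proof}

Let $\cB\subseteq\Br U$ be the finite group generated by the $\Sigma$-translates of the $\mathcal A_i$.

\section{Tamagawa measures}\label{s:tam}
Until Section \ref{ss:thin} we use the anticanonical height $H=H(y)H(z)H(w)$, formed from the usual height on $\PP^1$. Put $\an{a}_v=\max(1,|a|_v)$. The corresponding local Tamagawa measures are
\[
\tau_v=\frac{\mathrm dy\,\mathrm dz\,\mathrm dw}{|x|_v\an y_v\an z_v\an w_v},
\]
and $\tau=\tau_\infty\prod_p(1-1/p)^3\tau_p$. Both $H$ and the $\tau_v$ are $\Sigma$-invariant.

For $\cE\ge17$, let $S$ consist of $\infty$ and the primes $p\le\cE$. Equip $U_S=\prod_{v\in S}U(\Q_v)$ with the measure $\tau_S=\tau_\infty\prod_{p\le\cE}(1-1/p)^3\tau_p$, and put
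\[
U_S^\cB=\Big\{(P_v)\in U_S:\sum_{v\in S}\inv_v\mathcal A(P_v)=0\text{ for all }\mathcal A\in\cB\Big\}.
\]
This set is open and $\Sigma$-invariant. For a non-zero integer $a$, we write $a'$ for the largest positive divisor of $a$ with no prime factor $p\le\cE$.

Fix a small $\epsilon>0$. We write $\approx$ for equality up to a factor $1+O(\epsilon)$, with an absolute implied constant.

\begin{definition}
A \emph{box} is a set $\cD=\prod_{v\in S}\cD_v\subseteq U_S^\cB$ with the following properties.
\begin{itemize}
\item Each $\cD_v$ is the graph of a continuous square root $x$ of $f$ over a product $I^y_v\times I^z_v\times I^w_v$ of compact intervals or balls of positive measure.
\item The functions $x,y,z,w$ and $L_i(y,z)$ do not vanish on $\cD_v$. Their absolute values are constant if $v$ is finite, and vary by a factor of at most $1+\epsilon$ if $v=\infty$.
\end{itemize}
\end{definition}

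Every open subset of $U_S^\cB$ contains a finite disjoint union of boxes whose measure is arbitrarily close to its own. Given a box, put
\[
\nu_y=\vol(I^y_\infty)\prod_{p\le\cE}\Big(1-\frac1p\Big)\vol(I^y_p),\qquad \an y=\prod_{p\le\cE}\an y_p,
\]
and similarly for $z$ and $w$. Also put $|x|_S=\prod_{v\in S}|x|_v$ and $\varpi=\max_\cD\an y_\infty\an z_\infty\an w_\infty$. Then
\begin{equation}\label{eq:taubox}
\tau_S(\cD)\approx\frac{\nu_y\nu_z\nu_w}{\varpi\,|x|_S\an y\an z\an w}.
\end{equation}

Let $\cY$ be the set of $\by=(y_0,y_1)\in\Z^2$ such that $Y<y_1\le(1+\epsilon)Y$, no prime $p\le\cE$ divides $\by$, and $y_0/y_1\in I_v^y$ for all $v\in S$. Define $\cZ$ in the same way from $Z$ and the $I^z_v$. Each of these sets consists of the points of a trapezium that lie in certain residue classes modulo an integer $M$, where $M'=1$ and $M$ depends only on $\cD$. The density of the condition at $p$ is $(1-1/p)\vol(I_p^y)\an y_p^{-2}$. So for large $Y$ and $Z$ we have
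\begin{equation}\label{eq:base}
\#\cY\approx\epsilon\,\nu_y\an y^{-2}Y^2,\qquad \#\cZ\approx\epsilon\,\nu_z\an z^{-2}Z^2.
\end{equation}
We shall always assume that
\begin{equation}\label{eq:range}
Z\ge B^\epsilon,\qquad Z^3\le YB^{-\epsilon},\qquad Y^2Z^3\le B^{1-2\epsilon}.
\end{equation}
The notation $o(1)$ refers to $B\to\infty$ with $\epsilon,\cE,\cD$ fixed, uniformly in this range.

\section{Ternary quadratic forms}\label{s:conics}
In this section implied constants may depend on $\epsilon,\cE,\cD$ and on an arbitrarily small $\delta>0$.

For $b=(\by,\bz)\in\cY\times\cZ$, let $C_b$ be the conic \eqref{eq:conic}. Let $\mathcal N_b(T)$ be the number of its rational points in $\cD$ for which the denominator $w_1$ of $w$ is at most $T$. We abbreviate $L_i(m,n)'$ to $L_i'$ and $\Delta(m,n)'$ to $\Delta'$. For $d\ge1$, put $\chi_\bz(d)=\leg{-7z_0z_1}{d}$ if $d=d'$, and $\chi_\bz(d)=0$ otherwise. Define
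\[
\fS(b)=\mu^2(\Delta')\prod_{p>\cE}\Big(1-\frac1{p^2}\Big)\prod_{p\mid\Delta'}\frac{1+\chi_\bz(p)}{1+1/p}.
\]

\subsection{Local densities}
\begin{lemma}\label{lem:density}
Suppose that $\fS(b)>0$. Then $\by$ and $\bz$ are primitive, and $\mathcal N_b(T)\sim c_bT$ as $T\to\infty$, where
\[
c_b\approx\frac{\nu_w\an y\an z}{2YZ\,|x|_S\an w}\,\fS(b).
\]
\end{lemma}

\begin{proof}
As $\Delta'$ is squarefree, no prime $p>\cE$ divides both $m$ and $n$. So $\by$ and $\bz$ are primitive.

Let $p>\cE$. If $p\nmid\Delta'$, then $C_b$ has $s_p=p+1$ points modulo $p$, all smooth. If $p\mid L_i'$, then $m\equiv e_in\not\equiv0\bmod p$. By \eqref{eq:seven}, the coefficient of $w_0^2$ in \eqref{eq:conic} is then congruent to $-7k_i^2y_1^2z_0z_1$. The reduction is a pair of lines with $s_p=(1+\chi_\bz(p))p$ smooth points, and its singular point does not lift because $p^2\nmid\Delta'$. Thus $C_b$ is soluble outside $S$. It is soluble at $S$ by the definition of a box, so $C_b\cong\PP^1$.

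On $\cD$, the function $w_1$ agrees with an anticanonical height on $C_b$. The local Tamagawa measures are $\mathrm dw/|x|_\infty$ and $\mathrm dw/(|x|_p\an w_p)$. For $p>\cE$ each smooth residue disc has mass $|y_1z_1|_p/p$. Peyre's equidistribution theorem for $\PP^1$ \cite[\S6.2]{Peyre} gives $\mathcal N_b(T)\sim c_bT$, where $c_b$ is half the Tamagawa volume of the adelic set defined by $\cD$. That is,
\[
c_b\approx\frac12\cdot\frac{\nu_w}{|x|_S\an w}\prod_{p>\cE}\Big(1-\frac1p\Big)\frac{s_p}{p}\,|y_1z_1|_p.
\]
To finish, note that $\prod_{p>\cE}|y_1z_1|_p=\an y\an z/(y_1z_1)$ by the product formula.
\end{proof}

\subsection{A uniform count}
Let $W_b$ be the least value of $H(w)$ on $C_b(\Q)$. The next lemma is a version of the estimate of \cite{HB} which allows local conditions.

\begin{lemma}\label{lem:conic}
If $\fS(b)>0$ and $T>0$, then
\[
\mathcal N_b(T)=c_bT+O\big((YZ)^\delta(T/W_b)^{1/2+\delta}\big).
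\]
\end{lemma}

\begin{proof}
Extend a primitive solution of \eqref{eq:conic} to a basis of $\Z^3$. In the new coordinates the conic is $\xi_0\lambda(\xi_1,\xi_2)+\kappa(\xi_1,\xi_2)=0$, where $\lambda$ and $\kappa$ are integral forms of degrees $1$ and $2$ with resultant $\pm\Delta(m,n)$. The map
\[
\varphi(\bu)=\big({-\kappa(\bu)},\,u_1\lambda(\bu),\,u_2\lambda(\bu)\big)
\]
is two-to-one from primitive vectors $\bu\in\Z^2$ onto $C_b(\Q)$. Write $(\bw(\bu),X(\bu))$ for $\varphi(\bu)$ in the original coordinates.

For primitive $\bu$, the content of $\varphi(\bu)$ divides the resultant. Write it as $cd_1$ with $c'=1$ and $d_1\mid\Delta'$. The valuations of $\Delta(m,n)$ at primes in $S$ are fixed by $\cD$, so $c\ll1$. Consequently there is a modulus $M_1$, depending only on $\cD$ and divisible by exactly the primes in $S$, such that $\bu\bmod M_1$ determines $c$ and decides the conditions $\cD_p$. If $p\mid\Delta'$, then $p$ divides the resultant exactly once. So $\lambda$ is non-zero modulo $p$ and divides $\kappa$ modulo $p$. Hence $p\mid\varphi(\bu)$ if and only if $p\mid\lambda(\bu)$.

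Let $\cR$ be the set of $\bu\in\R^2$ that map into $\cD_\infty$ and have $|w_1(\bu)|\le1$. Two M\"obius inversions give
\begin{equation}\label{eq:mobius}
\mathcal N_b(T)=\frac12\sum_{\bu_0}\sum_{d_1d_2\mid\Delta'}\sum_{(k,M_1)=1}\mu(d_2)\mu(k)\,\#\big\{\bu\in\Lambda\cap\sqrt{cd_1T}\,\cR:\bu\equiv\bu_0\bmod M_1\big\}.
\end{equation}
Here $\bu_0$ runs over the permitted primitive classes, and $\Lambda=\{\bu\in k\Z^2:d_1d_2\mid\lambda(\bu)\}$.

After dividing $X$ by $y_1z_1$, the real conics $C_b$ lie in a compact family of smooth isotropic conics. Two quadratic parametrisations of a real conic differ by a linear substitution and a sign. There is therefore a Euclidean norm on $\R^2$ with $\|\bu\|^2\asymp|\bw(\bu)|$, uniformly in $b$. The region in \eqref{eq:mobius} has radius $O(\sqrt{d_1T})$ in this norm. For non-zero $\bu\in\Lambda$, the vector $\varphi(\bu)$ is divisible by $\operatorname{lcm}(d_1,k^2)$, so $\|\bu\|^2\gg \operatorname{lcm}(d_1,k^2)W_b$. The ratio of the radius to the first minimum of $\Lambda$ is thus $O(\varrho)$, where
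\[
\varrho=(T/W_b)^{1/2}\gcd(d_1,k)^{1/2}/k.
\]

Each cardinality in \eqref{eq:mobius} equals the area of the region divided by the covolume of $M_1\Lambda$, up to an error $O(\min(\varrho,\varrho^2))$. For $\varrho\gg1$ this is Davenport's lemma \cite{Davenport} in a reduced basis, as $\cR$ is semialgebraic of bounded complexity. For small $\varrho$ the set is empty and the main term is $O(\varrho^2)$. Since $\min(\varrho,\varrho^2)\le\varrho^{1+2\delta}$, the errors sum to the stated bound. The main terms sum to a constant multiple of $T$, and letting $T\to\infty$ shows that this constant is $c_b$.
\end{proof}

\subsection{Conics with a small point}
We use the following bound of Browning--Heath-Brown \cite[Theorem 6]{BHB}. Suppose that a ternary quadratic form has an integral matrix with determinant $D\ne0$, and let $D_0$ be the greatest common divisor of its $2\times2$ minors. For $R_1,R_2,R_3\ge1$, its number of primitive zeros with $|\xi_i|\le R_i$ is
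\begin{equation}\label{eq:BHB}
\ll|D|^\delta\Big(1+\big(R_1R_2R_3D_0^{3/2}/|D|\big)^{1/3}\Big).
\end{equation}

\begin{lemma}\label{lem:small}
For $1\le W\le Y$, the number of $b\in\cY\times\cZ$ with $\fS(b)>0$ and $W_b\le W$ is $O\big(Y^\delta(Z^2W^2+Y^2Z)\big)$.
\end{lemma}

\begin{proof}
There are $O(Z)$ primitive $\bz$ for which $-7z_0z_1$ is a square, and they contribute $O(Y^2Z)$. Fix any other primitive $\bz\in\cZ$ and a primitive $\bw$ with $|\bw|\le W$. We count the possible $\by$. By cyclic symmetry they lie on the conic
\[
X^2=z_1w_1\,l(m,n)\,y_0^2+h(m,n)\,y_0y_1+z_0w_0\,l(m,n)\,y_1^2,
\]
where now $(m,n)=(z_0w_1,z_1w_0)$. If $\Delta(m,n)=0$, then \eqref{eq:seven} shows that the right-hand side is $-7z_0z_1$ times the square of a non-zero rational linear form. In that case there is at most one $\by$.

Otherwise write $(m,n)=g(m_1,n_1)$ with $m_1,n_1$ coprime. The content of the right-hand side divides $z_1m\,l(m,n)$, $z_0n\,l(m,n)$ and $h(m,n)$. As $\bz$ is primitive, it divides $g^2m_1n_1l(m_1,n_1)$ and $g^2h(m_1,n_1)$. The forms $mn\,l$ and $h$ are coprime by \eqref{eq:disc} and \eqref{eq:seven}, so $D_0\ll g^2$. Since $X\ll YZW$, the bound \eqref{eq:BHB} leaves
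\[
\ll Y^\delta\Big(1+Y(ZW)^{1/3}\,|g\,\Delta(m_1,n_1)|^{-1/3}\Big)
\]
choices of $\by$.

The first terms contribute $O(Y^\delta Z^2W^2)$. The $O(Z^2)$ pairs with $w_0w_1=0$ contribute $O(Y^{4/3+\delta}Z^{7/3})$, which is acceptable because $Z^3\le Y$. For all other pairs, $(m,n)$ determines $(\bz,\bw)$ up to $O(Y^\delta)$ choices. At any point, three of the four $L_i(m_1,n_1)$ have size $\gg\max(|m_1|,|n_1|)$. So the sum of $|\Delta(m_1,n_1)|^{-1/3}$ over $|m_1|,|n_1|\le t$ with $\Delta\neq0$ is $O(t^{2/3})$. The remaining contribution is therefore
\[
\ll Y^{1+2\delta}(ZW)^{1/3}\sum_{g\ll ZW}g^{-1/3}(ZW/g)^{2/3}\ll Y^{1+3\delta}ZW.
\]
As $W\le Y$ and $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{Gowers uniformity}\label{s:gowers}
In this section implied constants depend only on $\epsilon$ and on a parameter $A>0$. Let $N$ be a large integer and put $R=N^{1/5}$. Let $\chi$ be a real Dirichlet character such that
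\begin{equation}\label{eq:chi}
\Big|\sum_{d\le t}\chi(d)\Big|\le t^{9/10}\qquad\text{for all }t\ge1.
\end{equation}
Define
\[
r(a)=\sum_{d\mid a}\chi(d)\ge0,\qquad r^\sharp(a)=2\sum_{d\mid a,\ d\le R}\chi(d).
\]
Let $a,q$ be integers and let $I\subseteq[-N,N]$ be an interval. We call $(a,q,I)$ \emph{admissible} if $\chi$ is a Dirichlet character modulo $|q|$, if $\chi(a)=1$, and if $N\le a+qn\le N^{2-\epsilon}$ for all $n\in I$.

We regard functions supported on $[-N,N]$ as functions on $\Z/\tilde N\Z$, for a prime $\tilde N$ between $100N$ and $200N$. All norms refer to the uniform probability measure on that group. Recall that $\|\phi\|_{U^3}^8$ is the value at $\phi_\omega=\phi$ of
\[
\an{(\phi_\omega)}=\mathbb E_{n,h_1,h_2,h_3}\prod_{\omega\in\{0,1\}^3}\mathcal C^{|\omega|}\phi_\omega(n+\omega\cdot\mathbf h),
\]
where $\mathcal C$ denotes complex conjugation.

\begin{prop}\label{prop:U3}
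Let $(a,q,I)$ be admissible and put $\phi(n)=\mathbf 1_I(n)\,(r-r^\sharp)(a+qn)$. Then $\|\phi\|_{U^3}\ll(\log N)^{-A}$.
\end{prop}

Let $\sigma_0$ be the divisor function. Van der Corput's inequality (see \cite{Landreau}) bounds $\sigma_0(k)^8$ by $O(\sum_{d\mid k,\,d\le\sqrt k}\sigma_0(d)^{O(1)})$. Since $\gcd(a,q)=1$, it gives
\begin{equation}\label{eq:moment}
\sum_{n\in I}\sigma_0(a+qn)^8\ll N(\log N)^{O(1)}.
\end{equation}

\subsection{Tools}
Call a quantity \emph{tame} if it is at most $\exp((\log\log N)^{O(1)})$, and write $X\lesssim X'$ if $X/X'$ is tame. A tame quantity is smaller than any fixed power of $N$, and it remains tame when raised to a power $(\log\log N)^{O(1)}$.

For nilmanifolds we follow the conventions of \cite[\S2]{Leng}. A \emph{tame nilsequence} is a sequence $F(g(n)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold of degree $2$, dimension $(\log\log N)^{O(1)}$ and tame complexity, $g$ is a polynomial sequence, and $F$ has tame Lipschitz norm. Shifts, conjugates and products of boundedly many tame nilsequences are tame. We need the following special cases of two theorems.

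\begin{theorem}[{\cite[Theorem 1.2]{LSS}}]\label{thm:LSS}
If $\phi_0$ is supported on $[-N,N]$, $|\phi_0|\le1$ and $\|\phi_0\|_{U^3}\gtrsim1$, then $|\sum_n\phi_0(n)\overline{\psi(n)}|\gtrsim N$ for some tame nilsequence $\psi$.
\end{theorem}

A real polynomial $\alpha_0+\alpha_1n+\alpha_2n^2$ is called \emph{major at scale $L$} if there is a tame integer $k\ge1$ with $\|k\alpha_j\|_{\R/\Z}\lesssim L^{-j}$ for $j=1,2$. We write $e(t)=e^{2\pi it}$.

\begin{theorem}[{\cite[Theorem 4]{Leng}}]\label{thm:Leng}
Let $F(g(n)\Gamma)$ be a tame nilsequence. Suppose that $F(cu)=e(\xi(c))F(u)$ for all $c\in[G,G]$, where $\xi\colon[G,G]\to\R$ is a non-zero frequency of tame size. Suppose also that $L\ge N^{\epsilon/3}$ and $|\sum_{1\le n\le L}F(g(n)\Gamma)|\gtrsim L$. Then there are at most $\dim G$ horizontal characters $\eta_i\colon G\to\R$ of tame size such that each $\eta_i\circ g$ is major at scale $L$, and $\xi([u,v])=0$ for all $u,v\in\bigcap_i\ker\eta_i$.
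\end{theorem}

We also use two classical facts, for $L\ge N^{\epsilon/3}$. \emph{Weyl's inequality} \cite[Proposition 4.3]{GT} says that a polynomial $\theta$ of degree at most $2$ with $|\sum_{1\le n\le L}e(\theta(n))|\gtrsim L$ is major at scale $L$. \emph{Vinogradov's lemma} \cite[Lemma 2.3]{MSTT} says the following for $j\in\{1,2\}$ and $0<\beta\le N^{-\epsilon/3}$. If $\|\alpha d^j\|_{\R/\Z}\le\beta$ for $\gtrsim L$ positive integers $d\le L$, then $\|k\alpha\|_{\R/\Z}\lesssim\beta L^{-j}$ for some tame integer $k\ge1$.

\subsection{Type I sums}
The argument follows the pattern of the type I estimates in \cite{MSTT,TT}. For $d$ coprime to $q$, the set
\[
P_d=\{n\in I: d\mid a+qn,\ a+qn>d^2\}
\]
is an arithmetic progression of difference $d$. Since $\chi(a+qn)=1$, pairing complementary divisors gives
\begin{equation}\label{eq:typeI}
\phi(n)=2\sum_{R<d\le N^{1-\epsilon/2}}\chi(d)\mathbf 1_{P_d}(n),
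\end{equation}
apart from an error $O(1)$ at the $O(N^{1-\epsilon/2})$ points where $a+qn$ is a square.

Suppose that $|\psi|\lesssim1$ and $|\sum_{n\in P}\phi(n)\psi(n)|\gtrsim N$ for a progression $P\subseteq I$. By \eqref{eq:typeI} and dyadic pigeonholing, there is $D\in[R,N^{1-\epsilon/2}]$ such that
\begin{equation}\label{eq:many}
\Big|\sum_{n\in P\cap P_d}\psi(n)\Big|\gtrsim\frac ND\quad\text{for $\gtrsim D$ integers $d\in[D,2D]$ coprime to $q$}.
\end{equation}

\begin{lemma}\label{lem:major}
Let $D\in[R,N^{1-\epsilon/2}]$, let $\ell\ge1$ be a tame integer, and let $\theta(n)=\alpha_0+\alpha_1n+\alpha_2n^2$. Suppose that for $\gtrsim D$ integers $d\in[D,2D]$ there is an integer $n_d\ll N$ such that $n\mapsto\theta(n_d+d\ell n)$ is major at scale $N/D$. Then $\theta$ is major at scale $N$.
\end{lemma}

\begin{proof}
By pigeonholing, we may assume that the same tame $k$ works for all these $d$. Then $\|k\ell^2\alpha_2d^2\|_{\R/\Z}\lesssim(D/N)^2$. Vinogradov's lemma gives a tame multiple $k_1$ of $k$ with $\|k_1\alpha_2\|_{\R/\Z}\lesssim N^{-2}$. The linear coefficient of $\theta(n_d+d\ell n)$ is $d\ell(\alpha_1+2\alpha_2n_d)$, so $\|k_1\ell\alpha_1d\|_{\R/\Z}\lesssim D/N$ for the same $d$. A second application of Vinogradov's lemma completes the proof.
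\end{proof}

\begin{lemma}\label{lem:phase}
There is no progression $P\subseteq I$ and real polynomial $\theta$ of degree at most $2$ with $|\sum_{n\in P}\phi(n)e(\theta(n))|\gtrsim N$.
\end{lemma}

\begin{proof}
Suppose otherwise. By \eqref{eq:moment} we have $\#P\gtrsim N$, so the difference $\ell$ of $P$ is tame. In \eqref{eq:many}, split $P\cap P_d$ into at most $\ell$ progressions of difference $d\ell$. Weyl's inequality and Lemma \ref{lem:major} show that $\theta$ is major at scale $N$. We can therefore cut $P$ into a tame number of progressions on which $e(\theta)$ is constant to within the reciprocal of any given tame quantity. Using \eqref{eq:moment} and passing to one of them, we may assume that $\theta=0$.

Let $n_0\in P$, and again write $\ell$ for the difference of $P$. Put $\varrho(d)=\gcd(d,\ell)$ if this number divides $a+qn_0$, and $\varrho(d)=0$ otherwise. For $d$ coprime to $q$ we have
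\[
\#(P\cap P_d)=\frac{\varrho(d)}d\,\#\{n\in P:a+qn>d^2\}+O(1).
\]
Moreover $\varrho(d)=\sum_{k\mid\gcd(d,\ell)}(\mu*\varrho)(k)$. Hence \eqref{eq:typeI} gives
\[
\sum_{n\in P}\phi(n)=2\sum_{n\in P}\sum_{k\mid\ell}\frac{(\mu*\varrho)(k)\chi(k)}k\sum_{R/k<d<\sqrt{a+qn}/k}\frac{\chi(d)}d+O(N^{1-\epsilon/2}).
\]
By \eqref{eq:chi} and partial summation this is $\lesssim NR^{-1/10}+N^{1-\epsilon/2}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nil}
There is no interval $P\subseteq I$ and tame nilsequence $F(g(n)\Gamma)$ such that $|\sum_{n\in P}\phi(n)F(g(n)\Gamma)|\gtrsim N$.
\end{lemma}

\begin{proof}
Suppose otherwise. We shall reduce to Lemma \ref{lem:phase}. By \eqref{eq:moment}, we may alter the nilsequence by the reciprocal of a sufficiently large tame quantity. We may also split it into a tame number of pieces and keep one.

Identify $G$ with $\R^k$ by exponential coordinates in the Mal'cev basis, so that the group law is $u*v=u+v+\frac12[u,v]$. The structure constants have tame size and a tame common denominator. Consequently $Q\Z^k\subseteq\Gamma\subseteq Q^{-1}\Z^k$ for a tame integer $Q$, and every coset $u\Gamma$ has a representative of tame size. The right-invariant distance between points $u,v$ of tame size is $\lesssim|u-v|$. Write the filtration as $G=G_1\supseteq G_2$, with $G_2$ central. Then $g(n)=g_0+g_1n+g_2n^2$ with $g_2\in G_2$. After multiplying on the right by an element of $\Gamma$, we may assume that $g_0$ has tame size.

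Fourier approximation along $[G,G]$ (see \cite[Appendix A]{Leng}) allows us to assume that $F(cu)=e(\xi(c))F(u)$ for $c\in[G,G]$, with $\xi$ of tame size. We claim that there are horizontal characters $\eta_i$ of tame size such that
\begin{equation}\label{eq:eta}
\|\eta_i(g_j)\|_{\R/\Z}\lesssim N^{-j}\quad(j=1,2),\qquad \xi([G',G'])=0,\quad\text{where }G'=\bigcap_i\ker\eta_i.
\end{equation}
If $\xi=0$, take the empty family. Otherwise apply Theorem \ref{thm:Leng} to each progression in \eqref{eq:many}. The number of possible families $(\eta_i)$ is tame, so one family occurs for $\gtrsim D$ values of $d$. By Lemma \ref{lem:major}, each $\eta_i\circ g$ is major at scale $N$. Replacing the $\eta_i$ by tame multiples proves the claim.

For $j=1,2$, apply Cramer's rule to a maximal subfamily of the $\eta_i$ that is linearly independent on $G_j$. By \eqref{eq:eta} this yields $\beta_j,\gamma_j\in G_j$ such that $|\beta_j|\lesssim N^{-j}$, the vector $\gamma_j$ is rational with tame denominator, and $g_j-\beta_j-\gamma_j\in G'$. Put
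\[
\beta(n)=g_0+\beta_1n+\beta_2n^2,\qquad\gamma(n)=\gamma_1n+\gamma_2n^2,\qquad \tilde g(n)=\beta(n)^{-1}*g(n)*\gamma(n)^{-1}.
\]
Then $\tilde g$ takes values in $G'$. It is a polynomial of degree at most $2$, because the quadratic coefficients above are central. The values of $\gamma$ commute, so $\gamma(n)\Gamma$ has a tame period. Cut $P$ into a tame number of progressions on which $\gamma(n)\Gamma$ is constant and $\beta(n)$ is nearly constant. On one of them, $\phi$ correlates with $\Phi(\tilde g(n))$, where
\[
\Phi(u)=F(\beta_0*u*\gamma_0\Gamma)\qquad(u\in G').
\]
Here $\beta_0$ and $\gamma_0$ have tame size, and $\gamma_0$ has tame denominator.

For $u,v\in G'$ we have $u+v=(-\frac12[u,v])*u*v$ and $\gamma_0^{-1}*v*\gamma_0=v+[v,\gamma_0]$. By \eqref{eq:eta}, it follows that $\Phi(u+v)=\Phi(u)$ for all $v\in G'\cap Q_1\Z^k$, for a suitable tame integer $Q_1$. This lattice contains a basis of $G'$ of tame size. In that basis $\Phi$ is a function on a standard torus, with tame Lipschitz norm. Its Fej\'er means approximate $\Phi(\tilde g(n))$ by a tame number of phases $e(\theta(n))$ with $\deg\theta\le2$ and tame coefficients. This contradicts Lemma \ref{lem:phase}.
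\end{proof}

Theorem \ref{thm:LSS} does not apply directly to the unbounded function $\phi$, so we apply it to dual functions instead. This is a form of the densification argument of Conlon--Fox--Zhao \cite{CFZ}, which was used for inverse theorems in \cite{TT,TW}.

\begin{proof}[Proof of Proposition \ref{prop:U3}]
Suppose that $\|\phi\|_{U^3}\ge(\log N)^{-A}$. Start with $\phi_\omega=\phi$ for all $\omega$, so that $|\an{(\phi_\omega)}|\gtrsim1$ and $\|\phi_\omega\|_8\lesssim1$ by \eqref{eq:moment}. We show that any one $\phi_\omega$ can be replaced by the restriction to $[-N,N]$ of a tame nilsequence without losing these two properties.

Fix the other seven functions. Then $|\an{(\phi_\omega)}|=|\mathbb E_n\phi_\omega(n)\overline{\Psi(n)}|$, where $\Psi$ is supported on $[-N,N]$ and does not depend on $\phi_\omega$. H\"older's inequality gives $|\Psi|\lesssim1$, and Cauchy--Schwarz gives $\|\Psi\|_2\gtrsim1$. Substitute $\Psi$ for $\phi_\omega$. The Gowers--Cauchy--Schwarz inequality and the bound $\|\cdot\|_{U^3}\le\|\cdot\|_8$ then give $\|\Psi\|_2^2\lesssim\|\Psi\|_{U^3}$. By Theorem \ref{thm:LSS}, applied to $\Psi/\|\Psi\|_\infty$, the function $\Psi$ correlates with a tame nilsequence. This nilsequence is the required replacement.

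Make the replacement for the seven indices $\omega\ne0$ in turn, and then choose $\mathbf h$ by the pigeonhole principle. We find that $\phi$ correlates on an interval with a product of seven tame nilsequences. This contradicts Lemma \ref{lem:nil}.
\end{proof}

\subsection{Four linear forms}
\begin{corollary}\label{cor:four}
Let $\cR\subseteq[-N,N]^2$ be convex, and suppose that $(a_i,q_i,L_i(\cR))$ is admissible for $1\le i\le4$. Let $\mathcal K\subseteq\Z^2$ be a residue class modulo $k\ge1$. Then
\[
\sum_{(s,t)\in\cR\cap\mathcal K}\prod_{i=1}^4r(a_i+q_iL_i(s,t))=\frac{16\vol(\cR)}{k^2}\sum_{d_1,\dots,d_4\le R}\chi(d_1d_2d_3d_4)\varrho(\mathbf d)+O\Big(\frac{N^2}{(\log N)^A}\Big),
\]
where $\varrho(\mathbf d)$ is the density in $\mathcal K$ of the points with $d_i\mid a_i+q_iL_i(s,t)$ for all $i$.
\end{corollary}

\begin{proof}
With $r^\sharp$ in place of $r$, the formula holds with error $O(NR^4)$ by counting points in cosets of lattices. So it suffices to replace the four factors $r$ by $r^\sharp$, one at a time.

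For functions $\phi_i$ on $\Z/\tilde N\Z$ we have
\begin{equation}\label{eq:vN}
\Big|\mathbb E_{s,t}\prod_{i=1}^4\phi_i(L_i(s,t))\Big|\le\|\phi_1\|_{U^3}\|\phi_2\|_4\|\phi_3\|_4\|\phi_4\|_4,
\end{equation}
and similarly with the indices permuted. Indeed, put $\partial_u\phi(n)=\phi(n)\overline{\phi(n+u)}$. Cauchy--Schwarz along the kernel of $L_4$, followed by Fourier expansion of the remaining threefold average, bounds the square of the left-hand side by $\|\phi_4\|_2^2\|\phi_2\|_4^2\|\phi_3\|_4^2\,\mathbb E_u\|\partial_u\phi_1\|_{U^2}$. The last average is at most $\|\phi_1\|_{U^3}^2$.

Cover $\cR$ by squares of side $N(\log N)^{-A_1}$, with $A_1$ large in terms of $A$. The squares meeting the boundary are negligible, by H\"older's inequality and \eqref{eq:moment}. Any other square meets $\mathcal K$ in a product of two progressions. The Fourier coefficients of its indicator function have absolute sum $O((\log N)^2)$, and each linear phase can be absorbed into two of the functions in \eqref{eq:vN} that are measured in $\|\cdot\|_4$. The result now follows from \eqref{eq:vN}, \eqref{eq:moment} and Proposition \ref{prop:U3} with a larger value of $A$.
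\end{proof}

\section{The character sum}\label{s:char}
We now average the constants of Section \ref{s:conics}. Here implied constants are absolute unless a subscript $\cD$ indicates dependence on $\epsilon,\cE$ and $\cD$.

\begin{prop}\label{prop:mean}
For sufficiently large $\cE$, every box $\cD$, and $Y,Z$ in the range \eqref{eq:range},
\[
\sum_{b\in\cY\times\cZ}\fS(b)\ge\big(8-O(\cE^{-1/10})-o(1)\big)\,\#\cY\,\#\cZ.
\]
\end{prop}

\subsection{Good characters}
Call $\bz\in\cZ$ \emph{good} if the following conditions hold:
\begin{enumerate}
\item[(i)] $\bz$ is primitive and $z_0'$ is not a square;
\item[(ii)] $\sum_{p\mid z_0'z_1'}1/p\le\cE^{-1/2}$;
\item[(iii)] $\chi_\bz$ satisfies \eqref{eq:chi}.
\end{enumerate}

\begin{lemma}\label{lem:good}
The proportion of $\bz\in\cZ$ that are not good is $O(\cE^{-1/2})+o(1)$.
\end{lemma}

\begin{proof}
For $k\ll_\cD Z$ coprime to $M$, each residue class modulo $k$ contains a proportion $k^{-2}+O_\cD(1/(kZ))$ of $\cZ$. Also $z_0/z_0'$ is constant on $\cZ$. So (i) fails for a proportion $O(1/\cE)+o(1)$. The sum in (ii) has mean $O(1/\cE)+o(1)$, and Markov's inequality deals with (ii).

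For (iii), we claim that for large $B$ and all $t\ge1$,
\begin{equation}\label{eq:second}
\frac1{\#\cZ}\sum_{\bz\text{ satisfying (i)}}\Big|\sum_{d\le t}\chi_\bz(d)\Big|^2\ll t^{11/10}.
\end{equation}
For $t\le Z^{1/5}$, extend the sum to all of $\cZ$ and expand the square. There are $O(t^{11/10})$ pairs $d_1,d_2$ whose product is a square, and the other pairs contribute $O_\cD(t^4/Z)$. For $t>Z^{1/5}$ we use Jutila's estimate \cite[Theorem 1]{Jutila}
\[
\sum_{|D|\le Q}\Big|\sum_{d\le t}\leg Dd\Big|^2\ll Qt(\log Q)^8,
\]
in which $D$ runs over non-squares congruent to $0$ or $1$ modulo $4$. Take $D=-28z_0z_1$ and remove the condition $d=d'$ by M\"obius inversion. Each $D$ arises $Z^{o(1)}$ times, so the left-hand side of \eqref{eq:second} is at most $tZ^{o(1)}$. This proves the claim.

By \eqref{eq:second}, the inequality $|\sum_{d\le j^5}\chi_\bz(d)|\le\frac12j^{9/2}$ fails for a proportion $O(j^{-7/2})$ of these $\bz$. It therefore holds for all integers $j\ge\lfloor\cE^{1/5}\rfloor$, outside a proportion $O(\cE^{-1/2})$. Since $(j+1)^5-j^5\ll j^4$, this gives \eqref{eq:chi} for $t>\cE$. For $t\le\cE$ the sum in \eqref{eq:chi} equals $1$.
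\end{proof}

\subsection{Reciprocity}
Fix a good $\bz$ and write $\chi=\chi_\bz$. By the definition of a box, $L_i(m,n)=u_iL_i'$ with integers $u_i$ that depend only on $\cD$. Put $M_0=8\prod_{p\le\cE}p$, and enlarge $M$ so that $M_0u_i\mid M$ for all $i$. Quadratic reciprocity gives
\begin{equation}\label{eq:recip}
\chi(d)=\chi_0(d)\leg d{z_0'z_1'},
\end{equation}
where $\chi_0$ is a character modulo $M_0$.

Divide $\cY$ into \emph{classes} according to $y_0\bmod Mz_0$ and $y_1\bmod Mz_1$. On a class we may write $\by=(c_0+Mz_0s,\,c_1+Mz_1t)$ with $c_0,c_1\ll_\cD Z$. Here $(s,t)$ runs over the integer points of a trapezium $\cR$, whose area is $\asymp_\cD(Y/Z)^2$ and does not depend on the class. We have
\begin{equation}\label{eq:class}
L_i'=a_i+q_iL_i(s,t),\qquad q_i=Mz_0z_1/u_i,
\end{equation}
for some integers $a_i$. By \eqref{eq:recip}, $\chi$ is a Dirichlet character modulo $|q_i|$, so $\chi(L_i')=\chi(a_i)$ is constant on the class. Call the class \emph{positive} if $\chi(a_i)=1$ for all $i$.

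Solubility of the conic at $S$ would only determine the product of these four signs. The Brauer classes force all four to be equal, and this is the source of the factor $4$.

\begin{lemma}\label{lem:positive}
The proportion of classes that are positive is $\frac12-O(\cE^{-1/2})$.
\end{lemma}

\begin{proof}
By (ii), all but a proportion $O(\cE^{-1/2})$ of the classes have $\gcd(y_0,z_0')=\gcd(y_1,z_1')=1$. Consider such a class. The value of $\mathcal A_i$ at $(y,z)$ is $(-7z_0z_1,L_1L_i)$, with the forms evaluated at $(m,n)$.

Let $p>\cE$. If $p\mid z_0z_1$, then $p$ divides exactly one of $m$ and $n$. By \eqref{eq:disc}, $L_1L_i$ is then a non-zero square modulo $p$, so the Hilbert symbol at $p$ is $1$. If $p\nmid z_0z_1$, the symbol is $\chi(p)^{v_p(L_1L_i)}$. The product of the symbols over $v\in S$ is $1$, since $(y,z)$ lies below a point of $\cD\subseteq U_S^\cB$. Hilbert reciprocity now gives $\chi(L_1')\chi(L_i')=1$ for $i=2,3,4$.

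It remains to compute $\chi(L_1')$. By \eqref{eq:recip},
\[
\chi(L_1')=\chi_0(L_1')\leg{u_1}{z_0'z_1'}\leg{y_0z_1}{z_0'}\leg{-9y_1z_0}{z_1'}.
\]
Vary $y_0$ over the units modulo $z_0'$, keeping the other components of the class fixed. Only the third factor changes. As $z_0'$ is not a square, it takes each sign equally often.
\end{proof}

\subsection{The main term}
\begin{proof}[Proof of Proposition \ref{prop:mean}]
We have $\fS\ge0$, and all classes have asymptotically the same size. By Lemmas \ref{lem:good} and \ref{lem:positive}, it suffices to show that the mean of $\fS$ over a positive class, for good $\bz$, is at least $16-O(\cE^{-1/10})-o(1)$.

Choose $N\asymp_\cD Y/Z$ so that $|s|,|t|,|L_i(s,t)|\le N$ on $\cR$. The forms \eqref{eq:class} have size $\asymp_\cD YZ$ on $\cR$. By \eqref{eq:range} we have $YZ\gg_\cD NB^{2\epsilon}$ and $N^{2-\epsilon}\gg_\cD YZB^{\epsilon/2}$. So the triples $(a_i,q_i,L_i(\cR))$ are admissible for large $B$, and Corollary \ref{cor:four} applies to the weight
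\[
\Pi(s,t)=\prod_{i=1}^4r(L_i')\ge0.
\]

We evaluate its main term for $k=1$ and for $k=p^2$ with $p\nmid q_1$. Only tuples $\mathbf d$ coprime to $q_1$ matter. The function $\varrho$ is multiplicative, so we can write
\[
\varrho(\mathbf d)=\sum_{d_i=j_i\ell_i\ (1\le i\le4)}\frac{\varrho^*(\mathbf j)}{\ell_1\ell_2\ell_3\ell_4}
\]
with $\varrho^*$ multiplicative. For a prime $p\nmid kq_1$, any two of the forms \eqref{eq:class} are coordinates on $\Z_p^2$. Hence $\varrho(p,1,1,1)=1/p$, and similarly in the other positions, and $\varrho(p^{v_1},\dots,p^{v_4})\le p^{-v_i-v_j}$ for $i\ne j$. It follows that $\sum_{\mathbf v\ne0}|\varrho^*(p^{v_1},\dots,p^{v_4})|\ll p^{-2}$. If $k=p^2$, then $\varrho(p^{v_1},\dots,p^{v_4})\le\min(1,p^{2-\max v_i})$, and the corresponding sum at $p$ is $O(1)$.

Since $\chi(\ell)=0$ for $1<\ell\le\cE$, the bound \eqref{eq:chi} gives $\sum_{\ell\le u}\chi(\ell)/\ell=1+O(\cE^{-1/10})$ for all $u\ge1$. Write $\mathbb E$ for the mean over $\cR\cap\Z^2$. We conclude that
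\begin{equation}\label{eq:means}
\mathbb E\,\Pi=16+O(\cE^{-1/10})+o(1),\qquad \mathbb E\,\Pi\mathbf 1_{\mathcal K}=O(p^{-4})+O_{\cD,A}\big((\log N)^{-A}\big)
\end{equation}
for every residue class $\mathcal K$ modulo $p^2$.

It remains to pass from $\Pi$ to $\fS$. If $\Delta'$ is squarefree, then $\Pi=\prod_{p\mid\Delta'}(1+\chi(p))$. Therefore
\[
\fS\ge\prod_{p>\cE}(1-p^{-2})\cdot\Pi\cdot\Big(1-\sum_{p\mid\Delta'}\frac1p-\mathbf 1_{\mu(\Delta')=0}\Big).
\]
No prime factor of $q_1$ divides $\Delta'$, because $\chi(\Delta')=1$. For any other $p$, the conditions $p\mid\Delta'$ and $p^2\mid\Delta'$ define $O(p^3)$ and $O(p^2)$ classes modulo $p^2$, respectively. Put $P_0=(\log N)^{A_0}$, with $A_0$ a large constant. By \eqref{eq:means} with $A$ large in terms of $A_0$, the primes $p\le P_0$ lower the mean by at most $O(\sum_{p>\cE}p^{-2})+o(1)$.

The primes $p>P_0$ contribute $O(\log N/P_0)=o(1)$ to $\sum_{p\mid\Delta'}1/p$. If $p^2\mid\Delta'$, then either $p^2$ divides one $L_i'$ or $p$ divides two of them. The number of $(s,t)$ for which this happens with some $p>P_0$ is
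\[
\ll\sum_{P_0<p\le N^{1-\epsilon/2}}\Big(\frac{N^2}{p^2}+N\Big)+\sum_{P_0<p\le N^{2-\epsilon}}\Big(\frac{N^2}{p^2}+1\Big)\ll_\cD\frac{N^2}{P_0}.
\]
By H\"older's inequality and \eqref{eq:moment}, these points contribute $o(1)$ to $\mathbb E\,\Pi$. Hence $\mathbb E\,\fS\ge16-O(\cE^{-1/10})-o(1)$, as required.
\end{proof}

\section{Proof of the main results}\label{s:end}
\subsection{The lower bound}
\begin{theorem}\label{thm:lower}
Let $\epsilon>0$ be small and let $\cE\ge\epsilon^{-10}$. For every open set $\cO\subseteq U_S^\cB$,
\[
\liminf_{B\to\infty}\frac{\#\{P\in U(\Q)\cap\cO:H(P)\le B\}}{B(\log B)^2}\ge\Big(\frac23-O(\epsilon)\Big)\tau_S(\cO),
\]
with an absolute implied constant.
\end{theorem}

\begin{proof}
By the action of $\Sigma$, it suffices to prove the bound with $\frac19$ in place of $\frac23$ for the points with $H(z)<H(y)<H(w)$. We may also replace $\cO$ by a box $\cD$.

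Let $Y$ and $Z$ be powers of $1+\epsilon$ satisfying \eqref{eq:range}, and put
\[
T=\frac B{(1+\epsilon)^2\varpi YZ},\qquad W=YB^{-\epsilon}.
\]
For $b\in\cY\times\cZ$ with $\fS(b)>0$ and $W_b>W$, take the points counted by $\mathcal N_b(T)-\mathcal N_b(\epsilon T)$. They have $H\le\varpi y_1z_1w_1\le B$. For large $B$ they also have $H(z)<H(y)<H(w)$, because $T\gg_\cD YZ^2$. Different $b$ give different points.

Apply Lemma \ref{lem:conic}. Its error terms sum to at most
\[
B^{o(1)}(YZ)^2(T/W)^{1/2}\le B^{o(1)}\big(Y^2Z^3B^{1+\epsilon}\big)^{1/2}\le B^{1-\epsilon/2+o(1)}.
\]
By Lemma \ref{lem:small}, the condition $W_b>W$ excludes at most $(YZ)^2B^{-\epsilon+o(1)}$ values of $b$. Each has $c_bT\le B^{1+o(1)}(YZ)^{-2}$, so restoring them changes the sum of the main terms by $o(B)$. By Lemma \ref{lem:density}, Proposition \ref{prop:mean}, \eqref{eq:base} and \eqref{eq:taubox}, the number of points obtained for large $B$ is at least
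\[
(8-O(\epsilon))\cdot\frac{\epsilon^2\nu_y\nu_zY^2Z^2}{\an y^2\an z^2}\cdot\frac{\nu_w\an y\an z}{2YZ\,|x|_S\an w}\cdot\frac B{\varpi YZ}=(4-O(\epsilon))\,\epsilon^2\tau_S(\cD)B.
\]

In the coordinates $(\log Y,\log Z)/\log B$, the range \eqref{eq:range} differs by an area $O(\epsilon)$ from the triangle with vertices $(0,0)$, $(\frac12,0)$ and $(\frac13,\frac19)$. This triangle has area $\frac1{36}$. So there are $(\frac1{36}-O(\epsilon))\epsilon^{-2}(\log B)^2$ pairs $(Y,Z)$. Summing over them gives the constant $\frac4{36}=\frac19$.
\end{proof}

\subsection{Products, heights and thin sets}\label{ss:thin}
\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
In view of Lemma \ref{lem:geom}, the theorem is the case $(k,j)=(1,0)$ of the corollary. The product $V'$ is a rational, terminal Gorenstein Fano variety, and its smooth locus $U'=U^k\times(\PP^1)^j$ is geometrically simply connected. Its Picard group, effective cone and Tamagawa measure are the products of those of the factors. In particular $\rho=3k+j$ and $\mathrm H^1(\Q,\Pic U'_{\overline\Q})=0$. We now let $\cB\subseteq\Br U'$ be generated by the pullbacks of the earlier group from the $k$ factors $U$, and we define $U'_S$, $U_S'^{\cB}$ and $\tau_S$ as before.

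\emph{Products.} We claim that for every $\eta>0$, all large $\cE$ and every open $\cO\subseteq U_S'^{\cB}$,
\begin{equation}\label{eq:product}
\liminf_{B\to\infty}\frac{\#\{P\in U'(\Q)\cap\cO:H(P)\le B\}}{B(\log B)^{\rho-1}}\ge\Big(\Big(\frac43\Big)^k-\eta\Big)\frac{\alpha(U')}{(\rho-1)!}\,\tau_S(\cO).
\end{equation}
First take $H$ to be the product of the standard heights. For $V$ the claim is Theorem \ref{thm:lower}. For $\PP^1$, with $k=0$, it is Peyre's equidistribution theorem. Suppose that two sets have counting functions at least $(c_i-o(1))B(\log B)^{\rho_i-1}/(\rho_i-1)!$. Partial summation, as in \cite[\S1]{FMT}, gives the same bound for their product with $c_1c_2$ and $\rho_1+\rho_2$. This proves \eqref{eq:product} for products of open sets. Any open set contains a finite disjoint union of such products with almost the same measure, so the claim follows.

\emph{Heights.} Any other adelic metric agrees with the standard one at almost all places. For large $\cE$ it therefore changes $H$ to $\vartheta H$ and $\tau_S$ to $\vartheta^{-1}\tau_S$, where $\vartheta$ is a positive continuous function on $\prod_{v\in S}V'(\Q_v)$. Applying \eqref{eq:product} to disjoint open subsets of $\cO$ on which $\vartheta$ is almost constant proves it for every anticanonical height.

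\emph{The Brauer--Manin set.} Fix an integral model $\mathcal U$ of $U'$. The convergence factors make the product of the volumes $\tau_p(\mathcal U(\Z_p))$ converge \cite[Theorem 2.5]{CLT}, and $\tau(U'(\A))$ is finite \cite[Corollary 3.4]{CKRS}. For large $p$ the elements of $\cB$ vanish on $\mathcal U(\Z_p)$. So the set $U'(\A)^\cB$ of adelic points orthogonal to $\cB$ is the increasing union, over large $\cE$, of the sets $U_S'^{\cB}\times\prod_{p>\cE}\mathcal U(\Z_p)$. Hence
\[
\tau_S(U_S'^{\cB})\longrightarrow\tau(U'(\A)^\cB)\qquad(\cE\to\infty).
\]
The set $U'(\A)^\cB$ is open and closed and contains $U'(\Q)$. Its measure is therefore positive and at least $\tau(\overline{U'(\Q)})$.

\emph{Thin sets.} Let $\Omega_S$ be the closure of $\Omega\cap U'(\Q)$ in $U'_S$. We show that $\tau_S(\Omega_S)\to0$ as $\cE\to\infty$. We may assume that $\Omega$ comes from a single proper subvariety or a single cover. By the Lang--Weil estimates and \cite[Theorem 3.6.2]{Serre}, there are $c>0$ and infinitely many $p$ for which $\Omega$ misses a proportion at least $c$ of the residue discs of $\mathcal U(\Z_p)$. For large $p$ these discs have equal measure, and $\tau_p(\mathcal U(\Z_p))/\tau_p(U'(\Q_p))\to1$. Each large prime of this kind in $S$ therefore contributes a factor of at most $1-c/2$ to an upper bound for $\tau_S(\Omega_S)/\tau_S(U'_S)$. As $\tau_S(U'_S)$ is bounded, the assertion follows.

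Now apply \eqref{eq:product} to $\cO=U_S'^{\cB}\setminus\Omega_S$, and let $\cE\to\infty$ and then $\eta\to0$. We obtain
\begin{equation}\label{eq:final}
\liminf_{B\to\infty}\frac{\#\{P\in V'(\Q)\setminus\Omega:H(P)\le B\}}{B(\log B)^{\rho-1}}\ge\Big(\frac43\Big)^k\frac{\alpha(U')}{(\rho-1)!}\,\tau(U'(\A)^\cB).
\end{equation}
The right-hand side is positive and at least $(4/3)^k\CBT$.
\end{proof}

\begin{remark}\label{rem:original}
In \cite{BT} the closure of the rational points is taken in a resolution of singularities; see \cite[Remark 1.2]{CKRS}. The resulting Tamagawa number is at most $\tau(U'(\A))$. Choose $\cE$ so large that $\prod_{p>\cE}\tau_p(\mathcal U(\Z_p))/\tau_p(U'(\Q_p))>\frac9{10}$ and that $\cB$ vanishes on $\mathcal U(\Z_p)$ for $p>\cE$. Then change the metrics at $S$ so that nine tenths of the mass of $\tau_S$ lies in a small neighbourhood of a point of $U_S'^{\cB}$. For the resulting height we have $\tau(U'(\A)^\cB)>\frac34\tau(U'(\A))$. By \eqref{eq:final}, the original prediction also fails in every dimension at least three, whichever thin set is removed.
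\end{remark}

\begin{thebibliography}{99}
\bibitem{BT} V.~V.~Batyrev and Y.~Tschinkel, Tamagawa numbers of polarized algebraic varieties, \textit{Ast\'erisque} no.~251 (1998), 299--340.

\bibitem{BHB} T.~D.~Browning and D.~R.~Heath-Brown, Counting rational points on hypersurfaces, \textit{J. Reine Angew. Math.} \textbf{584} (2005), 83--115.

\bibitem{CLT} A.~Chambert-Loir and Y.~Tschinkel, Igusa integrals and volume asymptotics in analytic and adelic geometry, \textit{Confluentes Math.} \textbf{2} (2010), 351--429.

\bibitem{CKRS} S.~Chan, P.~Koymans, N.~Rome and T.~Santens, On the leading constant in Manin's conjecture, \textit{Preprint}, arXiv, November 2026.

\bibitem{CFZ} D.~Conlon, J.~Fox and Y.~Zhao, A relative Szemer\'edi theorem, \textit{Geom. Funct. Anal.} \textbf{25} (2015), 733--762.

\bibitem{Davenport} H.~Davenport, On a principle of Lipschitz, \textit{J. London Math. Soc.} \textbf{26} (1951), 179--183.

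\bibitem{FMT} J.~Franke, Y.~I.~Manin and Y.~Tschinkel, Rational points of bounded height on Fano varieties, \textit{Invent. Math.} \textbf{95} (1989), 421--435.

\bibitem{FLS} C.~Frei, D.~Loughran and E.~Sofos, Rational points of bounded height on general conic bundle surfaces, \textit{Proc. Lond. Math. Soc.} \textbf{117} (2018), 407--440.

\bibitem{GT} B.~Green and T.~Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \textit{Ann. of Math.} \textbf{175} (2012), 465--540.

\bibitem{HB} D.~R.~Heath-Brown, The distribution of rational points on conics, arXiv:2203.13889.

\bibitem{Jutila} M.~Jutila, On character sums and class numbers, \textit{J. Number Theory} \textbf{5} (1973), 203--214.

\bibitem{Landreau} B.~Landreau, A new proof of a theorem of van der Corput, \textit{Bull. London Math. Soc.} \textbf{21} (1989), 366--368.

\bibitem{LT} B.~Lehmann and S.~Tanimoto, A counterexample to Manin's conjecture for almost Fano varieties, arXiv:2611.08890.

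\bibitem{Leng} J.~Leng, Efficient equidistribution of nilsequences, arXiv:2312.10772.

\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm, arXiv:2402.17994.

\bibitem{LS} D.~Loughran and T.~Santens, The leading constant in Malle's conjecture, arXiv:2606.04983.

\bibitem{MSTT} K.~Matom\"aki, X.~Shao, T.~Tao and J.~Ter\"av\"ainen, Higher uniformity of arithmetic functions in short intervals I. All intervals, \textit{Forum Math. Pi} \textbf{11} (2023), e29.

\bibitem{Matthiesen} L.~Matthiesen, Linear correlations amongst numbers represented by positive definite binary quadratic forms, \textit{Acta Arith.} \textbf{154} (2012), 235--306.

\bibitem{Milnor} J.~Milnor, \textit{Singular Points of Complex Hypersurfaces}, Princeton University Press, 1968.

\bibitem{Peyre} E.~Peyre, Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano, \textit{Duke Math. J.} \textbf{79} (1995), 101--218.

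\bibitem{Reid} M.~Reid, Minimal models of canonical 3-folds, \textit{Adv. Stud. Pure Math.} \textbf{1} (1983), 131--180.

\bibitem{Serre} J.-P.~Serre, \textit{Topics in Galois Theory}, 2nd ed., A K Peters, 2008.

\bibitem{Takayama} S.~Takayama, Simple connectedness of weak Fano varieties, \textit{J. Algebraic Geom.} \textbf{9} (2000), 403--407.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen, Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions, arXiv:2107.02158.

\bibitem{TW} J.~Ter\"av\"ainen and M.~Wang, On the Green--Tao theorem for sparse sets, arXiv:2603.09281.
\end{thebibliography}
\end{document}
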